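\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\mb}{\mathbf}
\newcommand{\mr}{\mathrm}
\newcommand{\tG}{\widetilde G}
\newcommand{\tT}{\widetilde T}
\newcommand{\tN}{\widetilde N}
\newcommand{\tH}{\widetilde H}
\newcommand{\hO}{\widehat{\mathcal O}}
\newcommand{\lin}{\mathrm{lin}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\enuma}[1]{\begin{enumerate}[\textup{(}a\textup{)}] #1 \end{enumerate}}

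\begin{document}

\title[Principal series of covering groups]{Langlands and Shimura correspondences for principal series of covering groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\tG$ be a Brylinski--Deligne cover, of any degree $n$, of a split reductive group over any non-archimedean local field. We parametrize the irreducible genuine representations in the principal series of $\tG$ by enhanced parameters with values in Weissman's L-group. The enhancements are projective representations of component groups. We compute their 2-cocycle and show that it can be nontrivial, so the packets need not be those of the linear group with the same dual. We also prove a local Shimura correspondence, as an equivalence of Bernstein blocks, without assuming that $n$ is prime to the residual characteristic, and a global Shimura correspondence for unipotent residual representations.
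\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\textbf{Background and main results.}\\
Let $F$ be a non-archimedean local field of residual characteristic $p$, containing $n$ distinct $n$-th roots of unity. Let $G$ be a split connected reductive $F$-group and $\tG$ one of the $n$-fold covers of $G$ constructed by Brylinski and Deligne \cite{BrDe}. Weissman \cite{Wei3} attached to $\tG$ a complex dual group $G^\vee$ and an L-group. Two problems are basic to the resulting extension of the Langlands program \cite{GaGa}. The first is to parametrize the genuine irreducible representations of $\tG$ by L-parameters. The second, which goes back to Shimura, is to compare them, locally and globally, with the representations of the split linear group $G^\lin$ whose dual group is $G^\vee$.

For the principal series of linear groups, the local Langlands correspondence (LLC) was obtained through the work of Kazhdan--Lusztig \cite{KaLu}, Reeder \cite{Ree} and, in all residual characteristics, Solleveld \cite{SolQS}. Much less is known for covers. When $p\nmid n$, the Iwahori--Hecke algebra of $\tG$ was described by Savin \cite{Sav}, McNamara \cite{McN} and Gan--Gao \cite{GaGa}, which settles the unramified block. The depth-zero principal series of such tame covers have been studied by Gao--Gurevich--Karasiewicz \cite{GGK} and by R.~Wang. When $p\mid n$ the cover need not split over an Iwahori subgroup. The results known to us then concern particular double covers: the metaplectic group \cite{TaWo,HeWu} and simply laced groups over $\Q_2$ \cite{Kar}. The case $p\mid n$ cannot be avoided over a number field.

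We treat the entire principal series, for all $G$, $n$ and $p$. Let $\tT$ be the preimage of a split maximal torus. A genuine character $\chi$ of its centre determines an irreducible representation $\sigma_\chi$ of $\tT$ and a parameter $\varphi_\chi$. Let $\Irr(\tG)_\chi$ be the set of irreducible subquotients of the representation parabolically induced from $\sigma_\chi$. We put
\[
H=Z_{G^\vee}(\varphi_\chi),\qquad V=\{e\in\mf g^\vee:\mr{Ad}\,\varphi_\chi(\gamma)\,e=|\gamma|\,e\text{ for all }\gamma\in\mb W_F\}.
\]
For $e\in V$, let $\mc B_e^\chi$ be the variety of Borel subalgebras of $\mf g^\vee$ that contain $e$ and are stable under $\varphi_\chi$. In \S\ref{sec:int} we construct a central extension of $\pi_0(H)$ by $\C^\times$, whose class we call $\natural_\chi$. An \emph{enhancement} of $(\varphi_\chi,e)$ is an irreducible $\natural_\chi$-projective representation of $\pi_0(Z_H(e))$. We call it \emph{principal} if its restriction to $\pi_0(Z_{H^\circ}(e))$ has a constituent in common with $H^*(\mc B_e^\chi)$.

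\begin{thmintro}\label{thm:A} \textup{(Theorems \ref{thm:equiv} and \ref{thm:LLC})}\\
There is a bijection between $\Irr(\tG)_\chi$ and the set of $H$-conjugacy classes of pairs $(e,\rho)$, where $e\in V$ and $\rho$ is a principal enhancement of $(\varphi_\chi,e)$. It has the following properties.
\enuma{
\item Tempered representations correspond to bounded parameters.
\item Representations that are square-integrable modulo the centre correspond to bounded discrete parameters.
\item It comes from an equivalence between the category of finite-length representations with cuspidal support $\sigma_\chi$ and a category of modules over an Ext-algebra of sheaves on $V$.
}
\end{thmintro}

For split linear groups $\natural_\chi$ is trivial, and one might expect the same for their covers. That is false. We call a genuine character $\chi_0$ \emph{distinguished} if $\varphi_{\chi_0}$ acts trivially on $\mf g^\vee$. Such characters exist whenever the derived group $G_{\mr{der}}$ is simply connected. Let $\widehat T$ be the torus dual to $T$ and let $A$ be the kernel of the natural isogeny from $\widehat T$ to the maximal torus $T^\vee$ of $G^\vee$. The group $H^1(\mb W_F,A)$ carries a symplectic form $\langle\,,\rangle$, given by Hilbert symbols.

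\begin{thmintro}\label{thm:B} \textup{(Proposition \ref{prop:cocycle}, Theorems \ref{thm:odd} and \ref{thm:example})}
\enuma{
\item If a distinguished character exists, $\natural_\chi$ is given by the explicit formula \eqref{eq:cocycle}.
\item Let $n$ be odd and $G_{\mr{der}}$ simply connected. Lift $\varphi_\chi$ to $\xi:\mb W_F\to\widehat T$ and put $\delta(w)=\xi/w\xi\in H^1(\mb W_F,A)$. Then $\natural_\chi$ is the class of
\[
(w,w')\mapsto\langle\delta(w),w\delta(w')\rangle^{1/2}.
\]
\item Let $n>1$ be odd, let $F$ contain the $n^2$-th roots of unity, and let $\tG$ be the standard $n$-fold cover of $\SL_{n^2}(F)$. There is a unitary $\chi$ with $\pi_0(H)\cong(\Z/n\Z)^2$ for which the principal series of $\tG$ is $n$ times one irreducible representation. The principal series of $G^\lin$ with the same parameter has $n^2$ inequivalent summands.
}
\end{thmintro}

So there is no bijective Shimura correspondence for all principal series that respects parameters. There is one in the following situation. Fix a distinguished $\chi_0$. Then $\chi/\chi_0$ can be regarded as a character $\chi^\lin$ of the split maximal torus of $G^\lin$, or as a homomorphism $F^\times\to T^\vee$.

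\begin{thmintro}\label{thm:C} \textup{(Theorem \ref{thm:Shimura})}\\
Suppose that the centralizer of $\chi^\lin(\mf o_F^\times)$ in $G^\vee$ is connected. Then the Bernstein blocks of $\tG$ and $G^\lin$ attached to $\chi$ and $\chi^\lin$ are equivalent, and the equivalence preserves temperedness and square-integrability. In particular, for all $n$ and $p$, the block of $\chi_0$ is equivalent to the module category of the Iwahori--Hecke algebra of $G^\lin$.
\end{thmintro}

The hypothesis holds for every $\chi$ if the derived group of $G^\vee$ is a product of special linear and symplectic groups.

Since every finite place is now accessible, we can draw a global conclusion. Let $G$ be split semisimple over a totally imaginary number field containing the $n$-th roots of unity. (For $n\geq3$ every number field containing them is totally imaginary.) Let $\chi_0$ be an automorphic character that is distinguished at every place. We consider square-integrable automorphic forms that are spherical at the archimedean places. We call them \emph{unipotent} if their cuspidal support is a twist of $\sigma_{\chi_0}$ (for $\tG$), or of the trivial character (for $G^\lin$), by a positive real character.

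\begin{thmintro}\label{thm:D} \textup{(Theorem \ref{thm:global})}\\
Suppose that $\tilde\pi_v$ and $\pi_v$ have the same enhanced parameter at every finite place $v$. Then $\bigotimes_v\tilde\pi_v$ and $\bigotimes_v\pi_v$ have the same multiplicity in the unipotent residual spectra of $\tG$ and $G^\lin$.
\end{thmintro}

Combined with the known spherical residual spectrum of $G^\lin$ \cite{DHO,KaOk}, this attaches a residual representation of $\tG$ to every distinguished nilpotent orbit in $\mf g^\vee$. The regular orbit gives the theta representations of Kazhdan--Patterson \cite{KaPa} and their generalizations. Some covers of small rank were treated in \cite{Gao}.\\

\textbf{Strategy and outline.}\\
Our method is taken from the work of Solleveld and Xu on non-singular depth-zero representations of linear groups \cite{SoXu}. They localize the endomorphism algebra of Bernstein's progenerator, as in \cite{Hei,SolEnd}. What remains to be compared with the Galois side is a set of rank-one parameters and a 2-cocycle. They determine the cocycle by writing its extension as a Baer sum, of which one summand belongs to a base point and splits.

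This approach needs no types, which is why it survives when $p\mid n$. In \S\ref{sec:int} we show that all rank-one parameters equal $q$. Wild ramification drops out because of the identity in Lemma \ref{lem:mass}. In \S\ref{sec:Hecke} we describe the Hecke algebra of a block, and in \S\ref{sec:LLC} we identify its localizations with Ext-algebras. The Baer sum appears in \S\ref{sec:cocycle}. Here a distinguished character serves as the base point, and the remaining summand is pulled back from a finite Heisenberg group. Section \ref{sec:global} contains the global comparison.\\

\textbf{What remains open.}\\
We do not treat non-split groups or cuspidal supports other than $\tT$. For even $n$ our formula for $\natural_\chi$ involves the multiplication in $\tT$, and we have not rewritten it in terms of Galois cohomology. Theorem \ref{thm:B} suggests that the component groups of all L-parameters for $\tG$ should carry canonical central extensions. We construct these only for parameters of principal series.

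\section{Covering groups and their parameters}\label{sec:prelim}

Let $q$, $\mf o_F$, $\varpi$ and $\mr{val}$ be the residual cardinality, the ring of integers, a uniformizer and the valuation of $F$. We embed $\mu_n\subset F^\times$ in $\C^\times$. Representations of covers are smooth and genuine, that is, $\mu_n$ acts through this embedding. The $n$-th Hilbert symbol is written $(a,b)$.

Fix a split maximal torus $T\subset G$, with cocharacter lattice $Y$, roots $\Phi$ and Weyl group $W$. Let $\tN$ be the preimage of $N_G(T)$. We use the following facts from \cite{BrDe}, see also \cite{GaGa}. The cover determines a $W$-invariant quadratic form $Q:Y\to\Z$, whose bilinear form satisfies $B_Q(\alpha^\vee,y)=Q(\alpha^\vee)\alpha(y)$. Unipotent subgroups lift canonically to $\tG$. Let $u_\alpha:F\to\tG$ be the lift of a Chevalley system, and put
\[
w_\alpha(a)=u_\alpha(a)u_{-\alpha}(-a^{-1})u_\alpha(a),\qquad h_\alpha(a)=w_\alpha(a)w_\alpha(1)^{-1}.
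\]
With $(a,b)_\alpha:=(a,b)^{Q(\alpha^\vee)}$ and $t\in\tT$, we have
\begin{gather}
[y(a),y'(b)]=(a,b)^{B_Q(y,y')},\qquad h_\alpha(a)h_\alpha(b)=(a,b)_\alpha\,h_\alpha(ab),\label{eq:comm}\\
w_\alpha(1)\,t\,w_\alpha(1)^{-1}=t\,h_\alpha(\alpha(t)^{-1}).\label{eq:refl}
\end{gather}
The sets $w_\alpha(F^\times)=w_{-\alpha}(F^\times)$ are permuted by conjugation with $\tN$.

Let $n_\alpha=n/\gcd(n,Q(\alpha^\vee))$, so that $(\,,)_\alpha$ is a perfect pairing on $F^\times/F^{\times n_\alpha}$. The dual group $G^\vee$ has character lattice and roots
\[
\Lambda=\{y\in Y:B_Q(y,Y)\subset n\Z\},\qquad\bar\alpha=n_\alpha\alpha^\vee\quad(\alpha\in\Phi).
\]
Its coroots are the $\alpha/n_\alpha$. The centre $Z$ of $\tT$ is the preimage of the image of $\Lambda\otimes F^\times\to T$ \cite{Wei1}. Each genuine character $\chi$ of $Z$ is the central character of a unique irreducible representation $\sigma_\chi$ of $\tT$. We define characters of $F^\times$ by
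\[
\chi_\alpha(a)=\chi(h_\alpha(a^{n_\alpha})).
\]
Since $h_\alpha(a^{n_\alpha})=w_\alpha(a^{n_\alpha}b)w_\alpha(b)^{-1}$ for every $b$, and $\alpha(\Lambda)\subset n_\alpha\Z$, the above relations give
\begin{equation}\label{eq:chi}
(w\chi)_{w\alpha}=\chi_\alpha,\qquad\chi_{-\alpha}=\chi_\alpha^{-1},\qquad\chi_\alpha=1\ \Rightarrow\ s_\alpha\chi=\chi.
\end{equation}

About the L-group we need only this \cite{Wei3,GaGa,Gao}: the map $\chi\mapsto\varphi_\chi$ is injective and $W$-equivariant, $\varphi_\chi$ centralizes $T^\vee$, and it acts on the root space of $\bar\alpha$ through $\chi_\alpha$. Consequently $H^\circ$ has the roots $\bar\alpha$ with
\[
\alpha\in\Phi_\chi:=\{\alpha\in\Phi:\chi_\alpha=1\},
\]
and $N_H(T^\vee)/T^\vee$ is the stabilizer $W_\chi$. We write $W_\chi^\circ=W(\Phi_\chi)$. Then $W_\chi=W_\chi^\circ\rtimes R_\chi$ with $R_\chi\cong\pi_0(H)$.

A character $\chi_0$ is distinguished if $\Phi_{\chi_0}=\Phi$. This is slightly weaker than the notion in \cite{GaGa}. If $G_{\mr{der}}$ is simply connected, the elements $h_\alpha(a^{n_\alpha})$ with $\alpha$ simple generate a closed subgroup of $Z$ that meets $\mu_n$ trivially. By \eqref{eq:chi}, any genuine character trivial on that subgroup is distinguished.

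All Borel subgroups $B$ of $G$ are assumed to contain $T$. We write $\Phi(B)$ for the set of roots of $B$, $d(B,B')=|\Phi(B)\setminus\Phi(B')|$, and $I_B$ for normalized induction. The Bernstein decomposition, the geometric lemma, second adjointness and Bernstein's progenerators are available for covers \cite{FrPr}. So are Casselman's criteria \cite{BaJa} and the basic properties of intertwining integrals \cite{Li}.

\section{Intertwining operators and their parameters}\label{sec:int}

\subsection{Rank one} \

Let $J_{B'|B}:I_B(\sigma_\chi)\to I_{B'}(\sigma_\chi)$ be the standard intertwining operator, for the measures that give $u_\alpha(\mf o_F)$ volume one. It is rational under unramified twists of $\chi$. We put
\[
r_\alpha=\frac{L(0,\chi_\alpha)}{L(1,\chi_\alpha^{-1})}=
\begin{cases}\dfrac{1-q^{-1}x_\alpha^{-1}}{1-x_\alpha}&\chi_\alpha\text{ unramified, }x_\alpha:=\chi_\alpha(\varpi),\\[2mm]
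1&\chi_\alpha\text{ ramified.}\end{cases}
\]
For a character $\theta$ of $\mf o_F^\times$, let $c(\theta)$ be the least $i\geq1$ such that $\theta$ is trivial on $1+\varpi^i\mf o_F$.

\begin{lem}\label{lem:mass}
Let $m\mid n$. The sum of $q^{-c(\theta)}$ over the characters $\theta$ of $\mf o_F^\times$ with $\theta^m=1$ equals $m/q$.
\end{lem}
\begin{proof}
For the Haar probability measure on $\mf o_F^\times$,
\[
\int\theta(u)\,\mr{val}(1-u)\,du=\sum_{i\geq c(\theta)}\mr{vol}(1+\varpi^i\mf o_F)=\Big(\frac q{q-1}\Big)^2q^{-c(\theta)}.
\]
The sum of the left-hand side over $\theta$ is $\int\mr{val}(1-u^m)\,du$. As $1-u^m=\prod_{\zeta\in\mu_m}(1-\zeta u)$, that is $m$ times the term for $\theta=1$.
\end{proof}

The Plancherel measure of a cover of $\SL_2$ was expressed as a mean of linear Plancherel measures by Goldberg and Szpruch \cite{GoSz}. We derive such a formula, \eqref{eq:mean} below, in a way that is uniform in $n$ and $p$.

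\begin{prop}\label{prop:rankone}
Suppose that $\Phi(B)\setminus\Phi(B')=\{\alpha\}$. Put $m=n_\alpha$ and choose a representative $a_C$ for each coset $C\in F^\times/F^{\times m}$.
\enuma{
\item The operator $L(0,\chi_\alpha)^{-1}J_{B'|B}$ is regular. Where $\chi_\alpha=1$, it is a positive multiple (depending only on $F$ and $m$) of
\[
f\mapsto\Big[g\mapsto\sum\nolimits_C\sigma_\chi(h_\alpha(a_C))\,f(w_\alpha(1)g)\Big].
\]
\item $J_{B|B'}J_{B'|B}=c_\alpha\,r_\alpha r_{-\alpha}$, where $c_\alpha=c_{-\alpha}>0$ depends only on $F$, $m$ and $\chi_\alpha|_{\mf o_F^\times}$.
}
\end{prop}
\begin{proof}
By induction in stages we may assume that $G$ has semisimple rank one. Write $\sigma=\sigma_\chi$. From $u_{-\alpha}(-a^{-1})=u_\alpha(-a)h_\alpha(a)w_\alpha(1)u_\alpha(-a)$ we get
\begin{equation}\label{eq:J}
(J_{B'|B}f)(g)=\int_F\sigma(h_\alpha(a))\,f\big(w_\alpha(1)u_\alpha(-a)g\big)\,\frac{da}{|a|}.
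\end{equation}
Let $\omega$ be the character of $F^{\times m}$ with $\omega(a^m)=\chi_\alpha(a)$. For $a\in C$ we have $\sigma(h_\alpha(a))=\omega(a/a_C)\sigma(h_\alpha(a_C))$.

(a) Poles of \eqref{eq:J} can only come from a small neighbourhood of $a=0$, where the factor involving $f$ is constant. The integral of $\omega(a/a_C)\,da/|a|$ over the part of $C$ in that neighbourhood is zero if $\chi_\alpha$ is ramified. Otherwise it is $\mr{vol}(\mf o_F^{\times m})\,x_\alpha^k/(1-x_\alpha)$ for some $k\in\Z$.

(b) The composite is a scalar $j(\chi)$. By rationality we may assume that $\chi$ is unitary and $\chi_\alpha\neq1$. Then $J_{B|B'}$ is the adjoint of $J_{B'|B}$. We embed $I_B(\sigma)$ and $I_{B'}(\sigma)$ isometrically in $L^2(F,\sigma)$, by evaluation at $w_\alpha(1)u_\alpha(x)$ and at $u_\alpha(x)$ respectively. By \eqref{eq:J}, $J_{B'|B}$ becomes convolution with $\sigma(h_\alpha(a))/|a|$.

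Let $\psi$ be an additive character of conductor $\mf o_F$. On functions whose Fourier transform lies in $C_c^\infty(F^\times,\sigma)$, this convolution is the Fourier multiplier
\[
\Gamma(b)=\int_F\sigma(h_\alpha(a/b))\,\psi(a)\,\frac{da}{|a|}.
\]
As for Tate's gamma factors, the integral stabilizes at infinity and is continued analytically at $0$. The Plancherel formula gives $\|\Gamma(b)v\|^2=j(\chi)\|v\|^2$ for all $b\in F^\times$ and $v\in\sigma$. By \eqref{eq:comm},
\[
\Gamma(b)=(b,b)_\alpha^{-1}\sigma(h_\alpha(b))^{-1}\sum_C(b,a_C)_\alpha\,g_C\,\sigma(h_\alpha(a_C)),\qquad g_C=\int_C\omega(a/a_C)\psi(a)\frac{da}{|a|}.
\]
Averaging $\|\Gamma(b)v\|^2$ over $b\in F^\times/F^{\times m}$ yields $j(\chi)=\sum_C|g_C|^2$.

For a character $\theta$ of $F^\times$ with $\theta^m=\chi_\alpha$, the Tate integral $g(\theta)=\int\theta(a)\psi(a)\,da/|a|$ equals $\sum_C\theta(a_C)g_C$. Hence
\begin{equation}\label{eq:mean}
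j(\chi)=[F^\times:F^{\times m}]^{-1}\sum\nolimits_{\theta^m=\chi_\alpha}|g(\theta)|^2.
\end{equation}
For ramified $\theta$ we have $|g(\theta)|^2=q^{-c(\theta)}$. This settles the case of ramified $\chi_\alpha$. For unramified $\theta$, with $x=\theta(\varpi)$,
\[
|g(\theta)|^2=\Big|\frac{1-q^{-1}x^{-1}}{1-x}\Big|^2=q^{-1}+\frac{(1-q^{-1})^2}{|1-x|^2}.
\]
Suppose that $\chi_\alpha$ is unramified. By Lemma \ref{lem:mass} and the classical identity $\sum_{x^m=x_\alpha}|1-x|^{-2}=m^2|1-x_\alpha|^{-2}$, the sum in \eqref{eq:mean} equals
\[
m\cdot\frac mq+\frac{m^2(1-q^{-1})^2}{|1-x_\alpha|^2}=m^2r_\alpha r_{-\alpha}.\qedhere
\]
\end{proof}

We now normalize:
\[
r(B,B')=\prod_{\alpha\in\Phi(B)\setminus\Phi(B')}r_\alpha,\qquad
R_{B'|B}=r(B,B')^{-1}\Big(\prod_{\alpha\in\Phi(B)\setminus\Phi(B')}c_\alpha^{-1/2}\Big)J_{B'|B}.
\]
Proposition \ref{prop:rankone}.b and the product formula along minimal galleries imply
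\begin{equation}\label{eq:R}
R_{B''|B'}R_{B'|B}=R_{B''|B}\quad\text{for all }B,B',B''.
\end{equation}

\subsection{Extensions of Weyl groups} \

Consider the pairs $(x,a)\in\tN\times\mr{GL}(\sigma_\chi)$ such that $a\sigma_\chi(t)a^{-1}=\sigma_\chi(xtx^{-1})$ for all $t\in\tT$. Modulo the pairs $(t,\sigma_\chi(t))$, they form a central extension
\[
1\to\C^\times\to\mc E_\chi\to W_\chi\to1.
\]
We may always take $x$ above an integral point of $G$. Then $f\mapsto af(x^{-1}\cdot)$ is an isomorphism $I_B(\sigma_\chi)\to I_{xBx^{-1}}(\sigma_\chi)$. These isomorphisms depend only on the class of $(x,a)$, and they are compatible with the operators $R_{B'|B}$.

\begin{lem}\label{lem:lift}
For $\alpha\in\Phi_\chi$ there is a lift $\hat s_{\alpha,\chi}\in\mc E_\chi$ of $s_\alpha$ that acts as $R_{B'|B}$ whenever $\Phi(B)\setminus\Phi(B')=\{\alpha\}$. These lifts are involutions, $\hat s_{-\alpha,\chi}=\hat s_{\alpha,\chi}$, and conjugation by $w\in W$ carries $\hat s_{\alpha,\chi}$ to $\hat s_{w\alpha,w\chi}$.
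\end{lem}
\begin{proof}
By Proposition \ref{prop:rankone}.a, $R_{B'|B}$ is regular at $\chi$ and equals $f\mapsto bf(x\,\cdot)$, where
\[
x=w_\alpha(1),\qquad b=\kappa\sum\nolimits_C\sigma_\chi\big(w_\alpha(a_C)x^{-1}\big),
\]
and $\kappa>0$ depends only on $F$ and $n_\alpha$. This operator is $\tG$-equivariant, and invertible by \eqref{eq:R}. Hence $(x^{-1},b)$ defines an element of $\mc E_\chi$. Replacing $x$ by another element of $\tT x$ in the formula for $b$ does not change that element, so it depends only on the set $w_\alpha(F^\times)$. This proves the last two claims, and then \eqref{eq:R} gives $\hat s_{\alpha,\chi}^2=1$.
\end{proof}

\begin{cor}\label{cor:split}
The $\hat s_{\alpha,\chi}$ generate a normal subgroup of $\mc E_\chi$ that maps isomorphically onto $W_\chi^\circ$.
\end{cor}
\begin{proof}
Let $\hat s,\hat s'$ be the lifts of two simple reflections whose product has order $k$. The element $(\hat s\hat s')^{k-1}\hat s$ lies over $s'$ and is conjugate to $\hat s$ or $\hat s'$. By Lemma \ref{lem:lift} it equals $\hat s'$. So the Coxeter relations hold. Normality also follows from Lemma \ref{lem:lift}.
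\end{proof}

We define $\natural_\chi\in H^2(\pi_0(H),\C^\times)$ as the class of $\mc E_\chi/W_\chi^\circ$. Since $W_\chi=W_\chi^\circ\rtimes R_\chi$, inflation to $W_\chi$ is injective, and we identify $\natural_\chi$ with the class of $\mc E_\chi$.

\section{The Hecke algebra of a principal series block}\label{sec:Hecke}

Let $\mf s$ be the set of twists of a genuine character of $Z$ by unramified characters of $T$. It is a torsor under $T^\vee=\Hom(\Lambda,\C^\times)$. Let $\mc O$ be its coordinate ring, $\mb K$ its function field and $W_{\mf s}$ its stabilizer in $W$. We denote the associated Bernstein block by $\Rep(\tG)_{\mf s}$.

Let $\tT^1$ be the maximal compact subgroup of $\tT$. There is a unit $u$ such that $(\,\cdot\,,u)$ is unramified of order $n$. By \eqref{eq:comm}, an element of $\tT$ that commutes with all $y(u)$ has its valuation in $\Lambda$. So $Z\tT^1$ contains its own centralizer, and hence a maximal abelian subgroup $D$ of $\tT$. Extend some $\chi\in\mf s$ to $D$ and put
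\[
\Sigma=\mr{ind}_{D\cap\tT^1}^{\tT}(\chi).
\]
This is a free $\mc O$-module whose fibre at each $\chi'\in\mf s$ is $\sigma_{\chi'}$. Thus $\Sigma$ is a progenerator of the block $\mf s$ of $\tT$, and $\End_{\tT}(\Sigma)=\mc O$. Each $\Pi_B:=I_B(\Sigma)$ is a progenerator of $\Rep(\tG)_{\mf s}$.

Invertible $\mc O$-modules are free, so $\Sigma$ is isomorphic to its $W_{\mf s}$-conjugates. Using $\Sigma$ in place of $\sigma_\chi$ in the definition of $\mc E_\chi$, we get an extension
\[
1\to\mc O^\times\to\mc E_{\mf s}\to W_{\mf s}\to1.
\]
We identify all the spaces $\mb K\otimes_{\mc O}\Pi_B$ by means of \eqref{eq:R}. Then $\mc E_{\mf s}$ acts semilinearly on this space. A lift $\hat w$ of $w$ maps the lattice $\Pi_B$ onto $\Pi_{wB}$.

Let $\Phi_{\mf s}$ be the set of $\alpha$ for which $\chi_\alpha$ is unramified. For such $\alpha$ we have $x_\alpha\in\mc O^\times$, and $s_\alpha$ fixes the divisor $\{x_\alpha=1\}$ pointwise. We call a lift of $s_\alpha$ to $\mc E_{\mf s}$ \emph{admissible} if it specializes to $\hat s_{\alpha,\chi}$ at every point $\chi$ of that divisor. By Lemma \ref{lem:lift}, conjugates of admissible lifts are admissible.

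\begin{lem}\label{lem:adm}
\enuma{
\item For $\alpha\in\Phi_{\mf s}$ there is an admissible lift $\hat s_\alpha$. It is an involution, unique up to powers of $x_\alpha$.
\item Admissible lifts of the simple reflections of $\Phi_{\mf s}$ extend to a homomorphism $W(\Phi_{\mf s})\to\mc E_{\mf s}$.
}
\end{lem}
\begin{proof}
(a) The root $\bar\alpha$ is once or twice a primitive element of $\Lambda$. Accordingly $x_\alpha$ equals $y$ or $y^2$, for some $y\in\mc O^\times$ such that $\{y=1\}$ is a coset of a subtorus. We have $s_\alpha(y)=y^{-1}$.

Along $\{x_\alpha=1\}$, an arbitrary lift $\hat s$ equals $f(\chi)\hat s_{\alpha,\chi}$ for an invertible regular function $f$. Units on $\{y=1\}$ extend to $\mf s$, so we may assume that $f=1$ there. Then the unit $\hat s^2$ is a power of $y$. It is also $s_\alpha$-invariant, so $\hat s^2=1$. If $x_\alpha=y^2$, it follows that $f=\pm1$ on $\{y=-1\}$, and either $\hat s$ or $y\hat s$ is admissible. Finally, the units that equal $1$ on $\{x_\alpha=1\}$ are the powers of $x_\alpha$.

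(b) Let $\alpha\neq\beta$ be simple, and let $k$ be the order of $s_\alpha s_\beta$. As in Corollary \ref{cor:split}, $(\hat s_\alpha\hat s_\beta)^{k-1}\hat s_\alpha$ is an admissible lift of $s_\beta$. Therefore $(\hat s_\alpha\hat s_\beta)^k=x_\beta^i$ for some $i$. This element commutes with $\hat s_\alpha\hat s_\beta$, while $s_\alpha s_\beta$ does not fix $\bar\beta$. Hence $i=0$.
\end{proof}

When $\Phi(B)\setminus\Phi(B')=\{\alpha\}$, we put
\begin{equation}\label{eq:tau}
\tau_\alpha=r_\alpha(1-\hat s_\alpha)\ \text{ if }\alpha\in\Phi_{\mf s},\qquad\tau_\alpha=1\ \text{ otherwise.}
\end{equation}
Then $\tau_\alpha\Pi_B\subset\Pi_{B'}$. Indeed, by Proposition \ref{prop:rankone}.a the only possible pole is a simple one along $\{x_\alpha=1\}$, and admissibility makes the residue vanish.

For arbitrary $B,B'$ and $w\in W_{\mf s}$, choose a minimal gallery from $wB$ to $B'$. Let $\alpha_1,\dots,\alpha_l\in\Phi(wB)$ be the roots of its successive walls, and put $\tau_w=\tau_{\alpha_l}\cdots\tau_{\alpha_1}\hat w$.

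\begin{prop}\label{prop:basis}
The $\tau_w$ with $w\in W_{\mf s}$ form a basis of the left $\mc O$-module $\Hom_{\tG}(\Pi_B,\Pi_{B'})$.
\end{prop}
\begin{proof}
Abbreviate $d(w)=d(wB,B')$. In the expansion of $\tau_w$, every term that involves some $\hat s_{\alpha_i}$ corresponds to a folded gallery. Hence
\begin{equation}\label{eq:triang}
\tau_w\in r(wB,B')\,\hat w+\sum\nolimits_{d(u)<d(w)}\mb K\hat u.
\end{equation}
By the geometric lemma, the torsion-free module $\Hom_{\tG}(\Pi_B,\Pi_{B'})$ has rank at most $|W_{\mf s}|$. So each of its elements has the form $a=\sum_wa_w\hat w$ with $a_w\in\mb K$. By \eqref{eq:triang} and induction, it suffices to prove:
\begin{equation}\label{eq:lead}
\text{if }a_u=0\text{ whenever }d(u)>d(w),\text{ then }a_w\in\mc O\,r(wB,B').
\end{equation}
Let $U'$ be the unipotent radical of $B'$ and let $f\in\Pi_B$. The contribution of $u$ to $(af)(1)\in\Sigma$ is, up to a constant,
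\[
a_u\,r(uB,B')^{-1}\,(J_{B'|uB}\,\hat uf)(1).
\]
The last factor is an integral over the Bruhat cell $B\backslash Bu^{-1}U'$, which has dimension $d(u)$. Take $f$ supported so close to the point $Bw^{-1}$ that it vanishes on all other cells of dimension at most $d(w)$. Then only $w$ contributes. We can choose $f$ so that the integral is an element of an $\mc O$-basis of $\Sigma$, and \eqref{eq:lead} follows.
\end{proof}

Let $\chi_0$ be distinguished. We write $\chi^\lin$ for the pullback of $\chi/\chi_0$ to the split maximal torus $\Lambda\otimes F^\times$ of $G^\lin$. The map $\chi\mapsto\chi^\lin$ is injective, equivariant for $T^\vee\rtimes W$, and preserves each $\chi_\alpha$. It identifies $\mf s$ with an inertial class $\mf s^\lin$.

\begin{thm}\label{thm:Shimura}
Suppose that $W_{\mf s}=W(\Phi_{\mf s})$, or equivalently that $Z_{G^\vee}(\chi^\lin(\mf o_F^\times))$ is connected. Then
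\[
\Rep(\tG)_{\mf s}\cong\Rep(G^\lin)_{\mf s^\lin}.
\]
This equivalence preserves temperedness and square-integrability modulo the centre.
\end{thm}
\begin{proof}
By Lemma \ref{lem:adm}, $\mc E_{\mf s}\cong\mc O^\times\rtimes W_{\mf s}$, with all $s_\alpha$ admissible. By Proposition \ref{prop:basis}, $\End_{\tG}(\Pi_B)$ is then a subalgebra of $\mb K\rtimes W_{\mf s}$ that depends only on the $W_{\mf s}$-variety $\mf s$, the functions $x_\alpha$, the chamber $B$ and $q$. All of this applies to the trivial cover of $G^\lin$, with the same data. So the two progenerators have isomorphic endomorphism algebras.

By second adjointness, the $\mc O$-weights of $\Hom_{\tG}(\Pi_B,\pi)$ are the exponents in $\mf s$ of the Jacquet module of $\pi$ for the opposite of $B$. The bimodules $\Hom_{\tG}(\Pi_B,\Pi_{B'})$ also agree on the two sides, so these exponents match for all $B$. The real part of $\chi_0$ is central. If $\chi_0$ is unitary, Casselman's criteria now give the last claim. In general we can make $\chi_0$ unitary by twisting with a positive character of $G$, and from here on, as in Theorem \ref{thm:C}, we take it to be so normalized.
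\end{proof}

For $\mf s\ni\chi_0$ the right-hand side is the Iwahori-spherical block. This completes the proof of Theorem \ref{thm:C}.

\section{An LLC for the genuine principal series}\label{sec:LLC}

\subsection{Localization} \

In this section we do not need a distinguished character. Fix $\chi\in\mf s$. We use $z\mapsto\chi|\cdot|^z$, with $z\in\mf t^\vee$, as a local coordinate on $\mf s$. Let $\hO=\C[[\mf t^\vee]]$, with fraction field $\widehat{\mb K}$, and let $\widehat\Pi_B$ be the completion of $\Pi_B$ at $\chi$. Up to isomorphism, the completions at the other points of $W_{\mf s}\chi$ occur among the $\widehat\Pi_B$. Hence the category of finite-length representations with cuspidal support $\sigma_\chi$ is equivalent to that of finite-dimensional right modules over
\[
\mc A_\chi:=\End_{\tG}\Big(\bigoplus\nolimits_B\widehat\Pi_B\Big).
\]

The completion of $\Sigma$ is isomorphic to $\sigma_\chi\otimes\hO$, with $\tT$ acting through $|\cdot|^z$ on the second factor. So $\mc E_\chi$ acts on it, and
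\[
\mb A:=\bigoplus\nolimits_{w\in W_\chi}\widehat{\mb K}\,\hat w\qquad(\hat w\in\mc E_\chi)
\]
acts on the common space $\widehat{\mb K}\otimes\widehat\Pi_B$. For $\alpha\in\Phi_\chi$, the character $|\cdot|^z$ is trivial on $h_\alpha(F^\times)$ when $\bar\alpha(z)=0$. Thus $\hat s_{\alpha,\chi}$ acts as $R_{B'|B}$ along that whole hyperplane.

The proof of Proposition \ref{prop:basis} therefore applies with $W_\chi$ and $\hO$ in place of $W_{\mf s}$ and $\mc O$. After dropping units, the generators become
\begin{equation}\label{eq:tauloc}
\tau_\alpha=\begin{cases}\bar\alpha^{-1}(1-\hat s_{\alpha,\chi})&\text{if }\chi_\alpha=1,\\
\bar\alpha&\text{if }\chi_\alpha=|\cdot|,\\
1&\text{otherwise,}\end{cases}
\end{equation}
and $\Hom_{\tG}(\widehat\Pi_B,\widehat\Pi_{B'})=\bigoplus_{w\in W_\chi}\hO\,\tau_w\subset\mb A$.

\subsection{Comparison with the Galois side} \

The next construction is a version of the geometric realization of graded Hecke algebras \cite{Lus,AMS}. Choose a finite subgroup $\Gamma\subset\mc E_\chi/W_\chi^\circ$ that maps onto $\pi_0(H)$, with kernel $\mu\subset\C^\times$. Put $\tH=H\times_{\pi_0(H)}\Gamma$. Its identity component is $H^\circ$, and $N_{\tH}(T^\vee)/T^\vee$ is the preimage of $\Gamma$ in $\mc E_\chi$. The reflections of $H^\circ$ correspond to the $\hat s_{\alpha,\chi}$.

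Let $\mf b_B\subset\mf g^\vee$ be the Borel subalgebra with roots $-\bar\alpha$, $\alpha\in\Phi(B)$. It determines a Borel subgroup $H_B$ of $H^\circ$, a subspace $V_B=V\cap\mf b_B$ and a proper map
\[
p_B:X_B:=\tH\times^{H_B}V_B\longrightarrow V.
\]
Let $\mc S_B$ be the summand of $p_{B*}\C$ on which $\zeta\in\mu$ acts as $\zeta^{-1}$. We write $\widehat\Ext$ for equivariant Ext-groups, completed with respect to the grading.

\begin{thm}\label{thm:equiv}
There is an algebra isomorphism $\mc A_\chi\cong\widehat\Ext_{\tH}\big(\bigoplus_B\mc S_B,\bigoplus_B\mc S_B\big)$ that matches the idempotents attached to each $B$.
\end{thm}
\begin{proof}
Let $\mc F$ be an equivariant complex on which $\mu$ acts as on $\mc S_B$. Adjunction and restriction to the origin give a map
\[
\Ext^*_{\tH}(\mc F,\mc S_B)=\Ext^*_{T^\vee}(\mc F|_{V_B},\C)\longrightarrow\Ext^*_{T^\vee}(\mc F_0,\C),\qquad\phi\mapsto\phi^0.
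\]
The group $\mc E_\chi$ acts semilinearly on the target. The $T^\vee$-fixed points of $X_B$ lie over $0$ and are indexed by $N_{\tH}(T^\vee)/T^\vee$. By the localization theorem, each $g\in\Ext^*_{\tH}(\mc S_B,\mc S_{B'})$ determines a unique $a(g)=\sum_wa_w\hat w\in\mb A$ such that $(g\phi)^0=a(g)\phi^0$ for all $\mc F$ and $\phi$. The map $a$ is multiplicative.

Its image contains $\C[\mf t^\vee]$ and the $\hat w$. It also contains the elements \eqref{eq:tauloc}. If $\chi_\alpha=1$, then $V_B=V_{B'}$, and $\pm\tau_\alpha$ is integration along a $\mathbb P^1$-bundle followed by pullback. If $\chi_\alpha=|\cdot|$, then $V_{B'}=V_B\oplus\mf g^\vee_{\bar\alpha}$ and $\pm\tau_\alpha$ is the Gysin map. In the remaining cases $V_{B'}\subset V_B$ and $\tau_\alpha$ is restriction.

By \eqref{eq:triang}, it remains to see that $a$ is injective and that its image satisfies \eqref{eq:lead}. The group $\Ext^*_{\tH}(\mc S_B,\mc S_{B'})$ is a $\mu$-isotypic part of the equivariant Borel--Moore homology of $X_B\times_VX_{B'}$. Filter this variety by the distance between the two Borel subalgebras. The layers are disjoint unions of vector bundles
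\[
\tH\times^{H_{wB}\cap H_{B'}}(V_{wB}\cap V_{B'}).
\]
The homology of each is even and free of rank one over $\C[\mf t^\vee]$, so the long exact sequences of the filtration split. Consider a class supported in distance at most $d(wB,B')$. Its coefficient $a_w$ is its restriction to the above bundle, times the quotient of the Euler classes of the tangent spaces of $X_{B'}$ and of that bundle. Up to sign, the quotient is
\[
\prod_{\chi_\alpha=|\cdot|}\bar\alpha\ \Big/\prod_{\chi_\alpha=1}\bar\alpha,\qquad\alpha\in\Phi(wB)\setminus\Phi(B').
\]
That equals $r(wB,B')$ up to a unit of $\hO$, which proves both assertions.
\end{proof}

\subsection{Construction and properties} \

Let $\lambda$ be the real part of $\varphi_\chi$, viewed as an element of $\mf t^\vee$. For $e\in V$, choose an $\mf{sl}_2$-triple $(e,h,f)$ with $h\in\mr{Lie}(H)$. The parameter $(\varphi_\chi,e)$ is \emph{bounded} if $\lambda=h/2$. A bounded parameter is \emph{discrete} if $Z_H(e,h,f)$ is finite modulo $Z(G^\vee)$.

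Let $\mf l\supset\mf t^\vee$ be the reductive subalgebra whose roots are the $\bar\alpha$ such that $\chi_\alpha$ has positive real values. Then $\mr{Lie}(H)$ and $V$ are the eigenspaces of $\mr{ad}\,\lambda$ on $\mf l$ for the eigenvalues $0$ and $1$. Moreover $\mc B_e^\chi$ is a disjoint union of copies of the variety of Borel subalgebras of $\mf l$ that contain $\lambda$ and $e$. Let $\mc S_B^\circ$ be the direct image of the constant sheaf on $H^\circ\times^{H_B}V_B$. We use the Kazhdan--Lusztig classification for $\mf l$ in its geometric form \cite[Theorems 7.12, 8.2, 8.3]{KaLu}, \cite{Lus}:
\begin{itemize}
\item[(KL1)] A shift of $\mr{IC}(H^\circ e,\rho^\circ)$ is a summand of some $\mc S_B^\circ$ if and only if $\rho^\circ$ occurs in $H^*(\mc B_e^\chi)$.
\item[(KL2)] In that case, $\lambda$ is a nonnegative combination of the simple coroots of $\mf b_B\cap\mf l$, for all such $B$, if and only if $\lambda=h/2$. All these coefficients are positive if and only if in addition $e$ is distinguished in $\mf l$.
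\end{itemize}

\begin{thm}\label{thm:LLC}
Theorem \ref{thm:equiv} induces a bijection between $\Irr(\tG)_\chi$ and the $H$-conjugacy classes of pairs $(e,\rho)$ with $\rho$ principal. A representation is tempered if and only if its parameter is bounded. It is square-integrable modulo the centre if and only if its parameter is bounded and discrete.
\end{thm}
\begin{proof}
By the decomposition theorem, $\bigoplus_B\mc S_B$ is a sum of shifted simple perverse sheaves. The simple modules of its completed Ext-algebra correspond to the sheaves that occur \cite[\S8.6]{ChGi}. Each of these has the form $\mr{IC}(He,\rho^*)$ for an enhancement $\rho$.

Since $p_{B*}\C$ is induced from $\mc S_B^\circ$, such a sheaf occurs in $\mc S_B$ if and only if its restriction to $H^\circ$ has a summand in common with $\mc S_B^\circ$. The representation $H^*(\mc B_e^\chi)$ is self-dual. So by (KL1) this happens for some $B$ precisely when $\rho$ is principal. That gives the bijection.

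Let $\pi$ correspond to $(e,\rho)$. Then $\mr{IC}(He,\rho^*)$ occurs in $\mc S_B$ if and only if $\Hom_{\tG}(\widehat\Pi_B,\pi)\neq0$. Equivalently, $\sigma_\chi$ occurs in the Jacquet module of $\pi$ for the opposite of $B$. The roots of that Borel subgroup are positive multiples of the coroots of $\mf b_B$. By Casselman's criteria, $\pi$ is tempered (respectively square-integrable modulo the centre) if and only if, for all such $B$, $\lambda$ is a nonnegative (respectively positive) combination of the simple coroots of $\mf b_B$.

Now $\mc S_B$ depends only on $\mf b_B\cap\mf l$, and each closed Weyl chamber of $\mf l$ is a union of closed chambers of $\mf g^\vee$. So we may replace $\mf b_B$ by $\mf b_B\cap\mf l$ in these conditions, provided that in the second one we also require $\mf l$ to have the same centre as $\mf g^\vee$. The claims follow from (KL2).
\end{proof}

\section{The 2-cocycle as a Baer sum}\label{sec:cocycle}

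Let $\chi_0$ be distinguished. By Corollary \ref{cor:split}, $\mc E_{\chi_0}\to W$ splits. In other words, $\sigma_0:=\sigma_{\chi_0}$ extends canonically to $\tN$. We compare every other $\chi$ with this base point.

Extend $\chi/\chi_0$ to a character $\xi$ of $T$, so that $\sigma_\chi=\xi\otimes\sigma_0$. For $w\in W_\chi$, the character $\delta(w)=\xi/w\xi$ is trivial on $Z$. Hence there is $t_w\in\tT$, unique modulo $Z$, with
\[
[t_w,t]=\delta(w)(t)\quad\text{for all }t\in\tT.
\]
Let $\dot w\in\tN$ be the product of the $w_\alpha(1)$ along a reduced expression of $w$. Define $m=m(w,w')\in\tT$ by $\dot w\dot w'=m\,(ww')^{\cdot}$.

\begin{prop}\label{prop:cocycle}
The class $\natural_\chi$ is represented by
\begin{equation}\label{eq:cocycle}
(w,w')\mapsto\xi(m)^{-1}\,\chi_0\big(m^{-1}\,t_w\,\dot wt_{w'}\dot w^{-1}\,m\,t_{ww'}^{-1}\big).
\end{equation}
\end{prop}
\begin{proof}
Put $a_w=\sigma_0(t_w\dot w)$. For $t\in\tT$ and $t'=\dot wt\dot w^{-1}$,
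\[
a_w\sigma_\chi(t)a_w^{-1}=\xi(t)\,\delta(w)(t')\,\sigma_0(t')=\sigma_\chi(t').
\]
So $w\mapsto(\dot w,a_w)$ is a section of $\mc E_\chi$. Its cocycle is the scalar $\sigma_\chi(m)^{-1}a_wa_{w'}a_{ww'}^{-1}$. This is \eqref{eq:cocycle}, where the argument of $\chi_0$ lies in $Z$ because $\delta$ is a 1-cocycle.
\end{proof}

The image of $m(w,w')$ in $T$ is $\prod\alpha^\vee(-1)$, over the $\alpha>0$ with $w^{-1}\alpha<0$ and $(ww')^{-1}\alpha>0$ \cite[Lemma 2.1.A]{LaSh}. The following is well known.

\begin{lem}\label{lem:Tits}
The function $(w,w')\mapsto\prod\chi_\alpha(-1)$, over the same roots, is a coboundary on $W_\chi$. In particular $\natural_\chi$ is trivial for $n=1$.
\end{lem}
\begin{proof}
Tate's root numbers satisfy $\epsilon(\omega)\epsilon(\omega^{-1})=\omega(-1)$. Using \eqref{eq:chi}, one checks that the function is the coboundary of $w\mapsto\prod_{\alpha>0,\,w^{-1}\alpha<0}\epsilon(\chi_\alpha)$. For $n=1$ it is the cocycle of $\mc E_\chi$.
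\end{proof}

Now let $n$ be odd and $G_{\mr{der}}$ simply connected. Square roots are taken in $\mu_n$. Complete the simple coroots to a basis $(y_i)$ of $Y$. Choose lifts $\tilde y_i$ with $\tilde y_i(a)\tilde y_i(b)=(a,b)^{Q(y_i)}\tilde y_i(ab)$, taking $h_\alpha$ for a simple coroot $\alpha^\vee$. We define a section $s:T\to\tT$ by
\[
s\Big(\prod\nolimits_iy_i(a_i)\Big)=\prod\nolimits_{i<j}(a_i,a_j)^{-B_Q(y_i,y_j)/2}\prod\nolimits_i\tilde y_i(a_i).
\]
By \eqref{eq:comm} it satisfies
\begin{equation}\label{eq:s}
s(t)s(t')=[t,t']^{1/2}s(tt').
\end{equation}
For odd $n$ we have $[t,\alpha^\vee(\alpha(t))]=(\alpha(t),\alpha(t))_\alpha=1$. Hence \eqref{eq:refl} and \eqref{eq:s} show that $s$ is $W$-equivariant. The genuine character $\chi_0$ of $Z$ that is trivial on $Z\cap s(T)$ is distinguished, and we use it to view $\varphi_\chi$ as a map to $T^\vee$.

In dual terms, $\xi$ is then a lift of $\varphi_\chi$ to $\widehat T$. The character group of $\tT/Z=(Y/\Lambda)\otimes F^\times$ is $H^1(\mb W_F,A)$, where $A=\Hom(Y/\Lambda,\C^\times)$. Let $\langle\,,\rangle$ be the form on it that corresponds to the commutator on $\tT/Z$.

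\begin{thm}\label{thm:odd}
Under these assumptions $\natural_\chi$ is the class of $\langle\delta(w),w\delta(w')\rangle^{1/2}$. In particular it is trivial if $n$ is prime to $|\pi_0(H)|$.
\end{thm}
\begin{proof}
As $-1$ is an $n$-th power, $m\in Z$ and $\xi(\alpha^\vee(-1))=\chi_\alpha(-1)$. Take all $t_w$ in $s(T)$. By \eqref{eq:s} and the equivariance of $s$, the cocycle \eqref{eq:cocycle} becomes
\[
\xi(m)^{-1}\,[t_w,\dot wt_{w'}\dot w^{-1}]^{1/2}.
\]
Thus $\mc E_\chi$ is a Baer sum of two extensions. The first one splits by Lemma \ref{lem:Tits}.
\end{proof}

\begin{thm}\label{thm:example}
Let $n>1$ be odd and $\mu_{n^2}\subset F$. Let $\tG$ be the $n$-fold cover of $\SL_{n^2}(F)$ with $Q(\alpha^\vee)=1$. There is a unitary $\chi$ such that $I_B(\sigma_\chi)\cong\pi^{\oplus n}$ with $\pi$ irreducible, whereas $I_B(\chi^\lin)$ is a sum of $n^2$ inequivalent irreducible representations.
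\end{thm}
\begin{proof}
Index the coordinates by $(i,j)$ with $0\leq i,j<n$, and let $e_{ij}$ be the standard basis of $\Z^{n^2}\supset Y$. Choose $a_1,a_2\in F^\times$ such that $(a_1,a_2)$ has order $n$, and put $\eta_k=(a_k,\cdot\,)$. Since $\mu_n\subset F^{\times n}$, the $\eta_k$ are trivial on $\mu_n$. So $\eta_k=\theta_k^n$ for characters $\theta_k$ of $F^\times$. Let $\xi$ have coordinates $\theta_1^i\theta_2^j$, and put $\chi=\xi\chi_0$.

For $\alpha=e_{ij}-e_{i'j'}$ we have $\chi_\alpha=\eta_1^{i-i'}\eta_2^{j-j'}\neq1$. Thus $H^\circ=T^\vee$, $V=0$, and $W_\chi$ consists of translations of $(\Z/n\Z)^2$. Let $w_1$ and $w_2$ be the translations by $(1,0)$ and $(0,1)$. Since $t\in T$ has determinant one,
\[
\delta(w_1)(t)=\prod\nolimits_j\eta_1(t_{0j})^{-1},\qquad\delta(w_2)(t)=\prod\nolimits_i\eta_2(t_{i0})^{-1}.
\]
These are the commutators with $y_1(a_1)$ and $y_2(a_2)$, where
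\[
y_1=ne_{00}-\sum\nolimits_je_{0j},\qquad y_2=ne_{00}-\sum\nolimits_ie_{i0}.
\]
So they are trivial on $Z$, and $W_\chi=(\Z/n\Z)^2$. Modulo $nY$, $w_1$ fixes $y_2$ and $w_2$ fixes $y_1$. By Theorem \ref{thm:odd}, lifts of $w_1$ and $w_2$ to $\mc E_\chi$ have commutator
\[
[y_1(a_1),y_2(a_2)]=(a_1,a_2)^{(n-1)^2}=(a_1,a_2).
\]
The twisted group algebra of $W_\chi$ is therefore $M_n(\C)$. All $\tau_\alpha$ in \eqref{eq:tauloc} equal $1$, so this twisted group algebra is the endomorphism algebra of the unitary representation $I_B(\sigma_\chi)$. For $G^\lin$ it is $\C[W_\chi]$, by Lemma \ref{lem:Tits}.
\end{proof}

In this example $Z(G^\vee)\subset H^\circ$. The twist is thus not of the kind that comes from a character of $Z(G^\vee)$, as it does for inner forms.

\section{A global Shimura correspondence}\label{sec:global}

Let $k$ be a totally imaginary number field containing $\mu_n$, with adele ring $\mathbb A$ and completed zeta function $\xi_k=\prod_v\zeta_v$. Let $G$ be split semisimple over $k$. A Brylinski--Deligne cover $\tG(\mathbb A)$ splits over $G(k)$ and at the archimedean places. The spectral theory of \cite{MoWa} applies to it.

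Let $\chi_0$ be a genuine automorphic character of the centre of $\tT(\mathbb A)$ that is distinguished at every place. For constructions of such characters see \cite{GaGa}. The representation $\sigma_0=\bigotimes_v\sigma_{\chi_{0,v}}$ occurs exactly once in the automorphic forms on $\tT(\mathbb A)$ \cite{Wei2}.

Fix a real $\lambda\in\mf t^\vee$. Let $L^2(\tG)_\lambda$ be the space of square-integrable automorphic forms with cuspidal support $\sigma_0|\cdot|^\lambda$ that are spherical at the archimedean places. Define $L^2(G^\lin)_\lambda$ in the same way, with $|\cdot|^\lambda$.

At a finite place $v$, the character $\chi_v=\chi_{0,v}|\cdot|_v^\lambda$ has stabilizer $W_\lambda=W_{\chi_v}^\circ$. By Corollary \ref{cor:split} and \eqref{eq:tauloc}, the algebra $\mc A_v:=\mc A_{\chi_v}$ is the same for $\tG$ and for $G^\lin$. Representations $\tilde\pi_v$ and $\pi_v$ have the same enhanced parameter if and only if they give the same $\mc A_v$-module.

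We write $s_\alpha'=\bar\alpha(\lambda+z)$ and use the Gindikin--Karpelevich formula \cite{McN,Gao}. At almost all $v$ it says that $J_{B'|B}$ multiplies the normalized spherical vector by
\begin{equation}\label{eq:GK}
\prod\nolimits_{\alpha\in\Phi(B)\setminus\Phi(B')}\zeta_v(s_\alpha')/\zeta_v(s_\alpha'+1).
\end{equation}
At a complex place, the linear formula gives a constant times $1/s_\alpha'$ for each root. So \eqref{eq:GK} holds there too, up to a positive constant. Evaluating at $s_\alpha'=0$ shows that the canonical lifts of reflections preserve the spherical vectors. It follows that spherical representations correspond at almost all $v$.

The group $W$ now acts in two ways on the representations induced from the twists of $\sigma_0$. One action comes from $N_G(T)(k)$ and the automorphic realization of $\sigma_0$. The other is the product of the local splittings in Corollary \ref{cor:split}.

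\begin{lem}\label{lem:sign}
These two actions agree.
\end{lem}
\begin{proof}
They differ by a character $\varepsilon$ of $W$. Let $\alpha$ be simple and work in the associated Levi subgroup of semisimple rank one, with $s=s_\alpha'$ real. The automorphic intertwining operator is
\[
M(s)=\varepsilon(s_\alpha)\,c\,\frac{\xi_k(s)}{\xi_k(s+1)}\bigotimes\nolimits_vR_v^*(s),\qquad
R_v^*(s)=\frac{\zeta_v(1+s)}{\zeta_v(1-s)}\,\hat s_{\alpha,\chi_{0,v}}R_{B'|B},
\]
where $c>0$ and $v$ runs over a sufficiently large finite set of finite places. Each $R_v^*(s)$ is Hermitian, and $R_v^*(0)=1$ by Lemma \ref{lem:lift}. By Proposition \ref{prop:rankone} it is regular for $s\geq0$, invertible for $0\leq s<1$, and nonzero at $s=1$. So $R_v^*(1)$ is positive semidefinite and nonzero. By the Maass--Selberg relations \cite[\S IV.3]{MoWa}, the residue of $M(s)$ at $s=1$ is also positive semidefinite. Hence $\varepsilon(s_\alpha)=1$.
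\end{proof}

\begin{thm}\label{thm:global}
If $\tilde\pi_v$ and $\pi_v$ have the same enhanced parameter for all finite $v$, then the multiplicity of $\bigotimes_v\tilde\pi_v$ in $L^2(\tG)_\lambda$ equals that of $\bigotimes_v\pi_v$ in $L^2(G^\lin)_\lambda$.
\end{thm}
\begin{proof}
We express the first multiplicity in terms of data common to both groups. Let $S$ be a finite set of finite places outside which everything is unramified. Let $K=\prod_vK_v$ be a level that is small at $S$ and maximal elsewhere. We put
\[
P_v=\bigoplus\nolimits_B\widehat\Pi_{v,B}^{K_v},\qquad\mc I_B=\bigotimes\nolimits_{v\in S}\widehat\Pi_{v,B}^{K_v},\qquad\mc I=\bigoplus\nolimits_B\mc I_B,
\]
with tensor products over $\hO$. Here $P_v$ is a finitely generated projective $\mc A_v$-module. Its endomorphism algebra is the completed Hecke algebra of level $K_v$.

Identify the spaces $\widehat{\mb K}\otimes\mc I_B$ through the local operators $R_{B'|B}$. By \eqref{eq:GK}, the global intertwining operator $M_{B'|B}$ becomes the scalar $\prod_{\alpha\in\Phi(B)\setminus\Phi(B')}\varrho(s_\alpha')$, where
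\[
\varrho(s)=c\,\frac{\xi_k(s)}{\xi_k(s+1)}\prod_{v\in S}\frac{\zeta_v(1+s)}{\zeta_v(1-s)}.
\]
The constant $c>0$ is determined by the functional equation $\varrho(s)\varrho(-s)=1$. Fix $B_0$ and define
\[
\mr{CT}:\mc I\to\widehat{\mb K}\otimes\mc I_{B_0},\qquad\mr{CT}(\phi)=\sum\nolimits_{w\in W_\lambda}M_{B_0|wB}\,\hat w\phi\quad(\phi\in\mc I_B).
\]
By Lemma \ref{lem:sign}, $\hat w$ is the product of its local versions.

Consider a $K$-invariant antigenuine automorphic form with cuspidal support $\bar\sigma_0|\cdot|^{-\lambda}$. The components of exponent $-\lambda$ in its constant terms along the various $B$ define a continuous functional on $\mc I$, and this functional determines the form. Let $E(f,z)$ be an Eisenstein series induced from $\bar\sigma_0|\cdot|^{-\lambda-z}$. Choose a nonzero polynomial $\Delta$ such that $\Delta E(f,z)$ is holomorphic near $z=0$ for all $f$ of level $K$. By the formula for constant terms, the functionals attached to the Taylor coefficients of $\Delta E(f,z)$ are the Taylor coefficients of
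\[
\phi\mapsto\langle\Delta\,\mr{CT}(\phi),f\rangle.
\]
The map $\Delta\,\mr{CT}$ is a homomorphism of finitely generated $\hO^{W_\lambda}$-modules. By the Artin--Rees lemma, these Taylor coefficients therefore span all continuous functionals on $\mc I/\ker\mr{CT}$.

Every square-integrable form with this cuspidal support is a combination of iterated residues of Eisenstein series \cite[Chapters V--VI]{MoWa}, and hence of such Taylor coefficients. Call $B$ \emph{positive} if $\lambda$ lies in the open cone spanned by the simple roots of $B$. By Langlands' criterion \cite[Lemma I.4.11]{MoWa}, a form is square-integrable if and only if its functional vanishes on $\mc I_B$ for every $B$ that is not positive. With the Petersson pairing we conclude that
\begin{equation}\label{eq:quot}
L^2(\tG)_\lambda^K\ \cong\ \mc I\Big/\Big(\ker\mr{CT}+\sum\nolimits_{B\text{ not positive}}\mc I_B\Big),
\end{equation}
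as modules over the Hecke algebras at $S$.

The right-hand side of \eqref{eq:quot} is an additive functor of each $P_v$. It is defined in terms of the algebras $\mc A_v$, the function $\varrho$ and the positivity condition, all of which are the same for $G^\lin$. Apply to \eqref{eq:quot} a primitive idempotent for $\tilde\pi_v$ at each $v\in S$. On the left we obtain the multiplicity space of $\bigotimes_v\tilde\pi_v$. On the right we obtain the value of the functor at the indecomposable projective $\mc A_v$-modules attached to the $\tilde\pi_v$. These are also the projective modules attached to the $\pi_v$.
\end{proof}

\begin{cor}
Let $(e,h,f)$ be an $\mf{sl}_2$-triple in $\mf g^\vee$ with $e$ distinguished, and put $\lambda=h/2$. For finite $v$, let $\tilde\pi_v$ have the parameter $(\varphi_{\chi_v},0)$ with the trivial enhancement. Then $\bigotimes_v\tilde\pi_v$ occurs exactly once in $L^2(\tG)_\lambda$. In particular every $\tilde\pi_v$ is unitary, including those with $v\mid n$.
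\end{cor}
\begin{proof}
The corresponding $\pi_v$ are the spherical representations. Their product occurs exactly once in $L^2(G^\lin)_\lambda$ by \cite{DHO,KaOk}; see \cite{Mil,Heg} for direct constructions of it. Now apply Theorem \ref{thm:global}.
\end{proof}

\end{document}
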